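\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\begin{document}

\title{\Large\textbf{Eigenvalues of Schr\"odinger operators in periodic Euclidean domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the Dirichlet Laplacian in a connected periodic domain of~$\Real^3$, perturbed by a smooth periodic potential, can have an eigenvalue. Thomas' theorem on the absolute continuity of periodic Schr\"odinger operators therefore does not extend to Euclidean domains. Examples are constructed for lattices of periods of rank one, two and three. For rank one the domain is a waveguide of rectangular cross-section, arbitrarily close to a straight one, and combined Dirichlet and Neumann conditions are admitted too. The eigenfunctions decay doubly exponentially.
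\begin{itemize}
\item[\textbf{MSC\,2020:}] 35P05; 35J10; 35B60; 81Q37.
\item[\textbf{Keywords:}] periodic waveguides; absolute continuity; flat bands; Carleman estimates; moment problems.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $k\in\{1,2,3\}$. We call a connected open set $\Omega\subset\Real^3$ a \emph{$k$-periodic domain} if it is invariant under a lattice of translations of rank~$k$ and the quotient of~$\overline\Omega$ by this lattice is compact. The basic example for $k=1$ is the tube
\begin{equation}\label{tube}
 \big\{(x,y,z)\in\Real^3 \ \big|\ |y|<\eps\,a(x),\ |z|<\eps\,b(x)\big\},
\end{equation}
where $\eps>0$ and $a,b$ are smooth positive functions with a common period.

Let $-\Delta_D^\Omega$ be the Dirichlet Laplacian in $L^2(\Omega)$, and let~$V$ be a bounded real function with the same periods as~$\Omega$. By Floquet theory, $-\Delta_D^\Omega+V$ has no singular continuous spectrum. Hence its spectrum is absolutely continuous unless a band shrinks to an eigenvalue. It has generally been expected that this never happens, see \cite{Ku,SS}. We show that it does.

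\begin{Theorem}\label{Thm.main}
For each $k\in\{1,2,3\}$ there are a $k$-periodic Lipschitz domain $\Omega\subset\Real^3$ and a real periodic $V\in C^\infty(\overline\Omega)$ such that zero is an eigenvalue of $-\Delta_D^\Omega+V$ of infinite multiplicity. One of the eigenfunctions satisfies, with some $c,C>0$,
\begin{equation}\label{decay}
 \|w\|_{L^2(\Omega\setminus B_R)}\le C\exp\big(-e^{cR}\big)\qquad\mbox{for all}\quad R>0 .
\end{equation}
\end{Theorem}

Here $B_R$ is the ball of radius~$R$ about the origin. The boundary of~$\Omega$ consists of smooth faces meeting at nearly right angles. For $k=2,3$ the domain is a network of tubes. For $k=1$ we can be more specific.

\begin{Theorem}\label{Thm.tube}
For $k=1$, the domain of Theorem~\ref{Thm.main} can be taken of the form~\eqref{tube}, with $a,b$ arbitrarily close to~$1$ in the supremum norm and, for these $a,b$, with $\eps$ arbitrarily small.
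\end{Theorem}

Let us note two consequences.
\begin{enumerate}
\item[(a)] After magnification by $\eps^{-1}$, the waveguide is as close as we wish to the straight square tube, in any $C^l$ norm. In the straight tube no bounded periodic potential creates an eigenvalue~\cite{KF}. This property is therefore unstable under periodic deformations.
\item[(b)] Thomas' method~\cite{Th} rests on showing that the inverse of the Floquet fibre of $-\Delta_D^\Omega$ becomes arbitrarily small for suitable complex quasi-momenta. In our domains its norm is never below $1/\|V\|_\infty$, since the fibres of $-\Delta_D^\Omega+V$ are non-invertible for all complex quasi-momenta. So this estimate is false already for the Laplacian without a potential.
\end{enumerate}

Our starting point is the work of Krej\v{c}i\v{r}\'{\i}k~\cite{K} on a thin planar strip with Dirichlet and Neumann conditions on opposite sides. There the curvature~$\kappa$ acts as a potential $\kappa/\eps$, whose deep wells trap the particle. If such a geometry is repeated periodically, tunnelling should turn each trapped level into a band. The question is whether a band in a periodic waveguide can have zero width.

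The known results point to a negative answer. Absolute continuity holds for Schr\"odinger operators in the whole space~\cite{Th} and in straight cylinders and layers~\cite{KF,FK}. It holds in simply connected planar waveguides with Dirichlet, Neumann or Robin conditions~\cite{SW,SS}, where conformal mappings are available. For higher-dimensional waveguides, Friedlander~\cite{Fr} proved it under a mirror symmetry in the longitudinal variable. For thin tubes in~$\Real^3$ it is known at the bottom of the spectrum~\cite{BDE,MV}, and generic periodic coefficients are treated in~\cite{Gen}. The published examples of scalar second-order periodic operators with eigenvalues rely on coefficients too rough for unique continuation~\cite{Fil} or on the topology of the underlying manifold~\cite{KOS}. In Theorem~\ref{Thm.main} the principal part is the Euclidean Laplacian.

The eigenfunction is built from transverse modes of higher and higher order. In a wedge, the decay rates of different modes change at different speeds. By using one mode in each wedge and switching modes in between, one can raise the decay rate by a fixed factor per period. Switching of modes goes back to Pli\'s~\cite{Pl}, Miller~\cite{Mi} and Meshkov~\cite{Me}. The closest construction is that of Krymskii, Logunov and Pagano~\cite{KLP}, who obtain doubly exponential decay in a cylinder for non-periodic anisotropic coefficients. Here the walls take over the role of the anisotropy.

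The main difficulty is periodicity. One potential in one cell must perform all the infinitely many switches exactly. We build it from a sequence of thin and weak \emph{screens}. Each screen completes finitely many new switches and preserves the earlier ones. Later solutions cross it by means of a Carleman estimate, which is insensitive to the potential. The screens are found by the moment method~\cite{FR}. Treating more and more modes on shrinking intervals is an idea borrowed from Lebeau and Robbiano~\cite{LR}.

Section~\ref{Sec.geometry} describes the domains. Section~\ref{Sec.conversion} contains the theorem on simultaneous conversion of modes, from which Theorems~\ref{Thm.main} and~\ref{Thm.tube} are derived in Section~\ref{Sec.eigen}. Section~\ref{Sec.end} treats other boundary conditions and higher dimensions. It also comments on the case $V=0$, which we do not settle.

\section{Geometric preliminaries}\label{Sec.geometry}

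All functions are real-valued. We fix any $\lambda>1$ and put $M:=\lambda^6$. The other parameters are chosen in the following order: a small~$\delta$, a small~$\eps$, a large even integer~$L$ (only for $k\ge2$) and a large~$\tau$. Positive constants $c,C$ never depend on~$\tau$ or on the index~$m$ used below.

\subsection{Wedges and contractions}

A \emph{wedge} is a part of a tube~\eqref{tube} on which, after a shift of~$x$ and possibly an exchange of $(y,a)$ with $(z,b)$,
$$
 a(x)=x,\qquad b(x)=1,\qquad e^{-2\delta}M^{-1}\le x\le e^{2\delta}M .
$$
We place wedges one after another, with gaps of unit length, opening alternately in~$y$ and in~$z$. The ratio $a/b$ has the same value at the wide end of one wedge and at the narrow end of the next. We can thus fill the gaps periodically by smooth \emph{joints}, on each of which the total variation of $\log(a/b)$ is at most~$\delta$, keeping $\lambda^{-7}\le a,b\le\lambda^7$. This defines~$\Omega$ for $k=1$.

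In a wedge we write $(x,y)=(r\cos\vartheta,r\sin\vartheta)$. Its two \emph{collars} are the sets $|t|\le\delta$, where $t:=\log(M/r)$ near the wide end and $t:=\log(Mr)$ near the narrow end. Remove from every wedge the part between its two surfaces $t=\delta$. The components of what remains of~$\Omega$ are called \emph{junctions}. A junction is bounded by \emph{walls}, which lie in~$\partial\Omega$, and by the \emph{ends} $t=\delta$ of its collars. Note that $t$ increases as one leaves the junction. The junctions obtained so far are called \emph{contractions}.

\subsection{Nodes}

For $k\ge2$ we replace every $L$-th joint by a fixed smooth joint having $a=b=1$ on an interval of length two. Let these intervals be centred at $x\in(P/2)\Int$. For $k=2$ we take this tube, a copy along the $y$-axis, and their translates by $P\Int^2\times\{0\}$. For $k=3$ we add a copy along the line $\{x=P/2,\ y=0\}$ and translate by $P\Int^3$. The copies are placed so that the tubes cross in pairs at centres of their straight square parts.

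We round off each crossing so that~$\Omega$ is locally congruent to $\eps G\times(-\eps,\eps)$. Here $G$ is a fixed smooth simply connected planar domain which coincides with $\{|x|<1\}\cup\{|y|<1\}$ outside a compact set. The junctions containing the new joints are called \emph{nodes}. A node has two or four collars, and its shape does not depend on~$L$. The chain of $L$ wedges between neighbouring nodes is a \emph{link}.

In all cases $\overline\Omega$ is locally diffeomorphic to a convex set. Therefore the Dirichlet problem has $H^2$ regularity \cite[Thm.~3.2.1.2]{Gr}. A function on a part of~$\Omega$ is called \emph{regular} if it is locally $H^2$ up to the walls and vanishes on them. Harmonic functions are always assumed to be regular.

\subsection{Transverse modes}

Put $\alpha:=\arctan\eps$ and $\omega:=\pi/(2\alpha)$. We only use those~$\eps$ for which
\begin{equation}\label{omega}
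 \omega^2 \mbox{ is an integer and not a square.}
\end{equation}
In a wedge, the variables $Y:=\omega(\vartheta+\alpha)$ and $Z:=\pi(z+\eps)/(2\eps)$ range over $(0,\pi)$. A \emph{mode} is a pair $\eta=(p,q)$ of positive integers. We set $|\eta|:=\max\{p,q\}$ and $e_\eta:=\frac2\pi\sin pY\sin qZ$. A function $v=\sum v_\eta e_\eta$ is harmonic if and only if
\begin{equation}\label{ODE}
 v_\eta''=Q_\eta v_\eta,\qqu\quad Q_\eta:=\omega^2p^2+q^2s^2,\qquad s:=\frac{\pi r}{2\eps}.
\end{equation}
The prime denotes $\partial_t$ in a collar, and $r\partial_r$ when the whole wedge is considered. We have $c|\eta|^2\le Q_\eta\le C|\eta|^2$ and $|Q_\eta'|\le 2Q_\eta$.

Let $\|v(t)\|$ be the $L^2$ norm in $(Y,Z)$, and define the Wronskian
$$
 [v,w]:=\sum_\eta\big(v_\eta w_\eta'-w_\eta v_\eta'\big).
$$
It is a fixed multiple of the flux of $v\nabla w-w\nabla v$ through a cross-section. For harmonic $v,w$, every term of the sum is independent of~$t$.

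If~\eqref{ODE} holds on $[t-\rho,t+\rho]$ with $Q_\eta\ge\kappa^2$, the maximum principle and the convexity of $|v_\eta|$ give
\begin{equation}\label{convex}
 \max\big\{e^{\kappa\rho}|v_\eta(t)|,\ \rho|v_\eta'(t)|\big\}\le|v_\eta(t-\rho)|+|v_\eta(t+\rho)| .
\end{equation}
Averaging over~$\rho$, we get for harmonic~$v$
\begin{equation}\label{interior}
 \|v(t_0)\|+\rho\|v'(t_0)\|\le C\rho^{-1/2}\|v\|_{L^2(|t-t_0|<\rho)} .
\end{equation}

\section{Simultaneous conversion of modes}\label{Sec.conversion}

Throughout this section $J$ is a fixed junction.

\subsection{Weights, passages and the result}

We call $\psi\in C^\infty(\overline J)$ a \emph{weight} if it has the following properties.
\begin{enumerate}
\item[(W1)] $\nabla\psi\ne0$ in $\overline J$, and $\partial_\nu\psi\le0$ on the walls, where $\nu$ is the outer normal.
\item[(W2)] For some $\mu\in C^\infty(\overline J)$, the matrix $D^2\psi+\mu$ is positive definite on $(\nabla\psi)^\perp$, and $D^2\psi(\nabla\psi,\nabla\psi)>\mu|\nabla\psi|^2$, everywhere in~$\overline J$.
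\item[(W3)] In the collars, $\psi$ depends on~$t$ only. In one of them, the \emph{entrance}, $\psi'>0$. In the others, the \emph{exits}, $\psi'<0$ and $\psi$ is smaller than anywhere in the entrance.
\end{enumerate}

Fix constants $\Gamma>1$, $c_0$, $C_0$ and a sequence $\psi_1,\psi_2,\dots$ taken from a finite set of weights. Put
$$
 T_m:=\tau\Gamma^m,\qquad \varphi_m:=T_m\psi_m,\qquad d_m:=\frac{\delta m}{2m+2}.
$$
A \emph{passage of order}~$m$ is a collection of harmonic functions $h^\sigma=u^\sigma(t)e_{\xi^\sigma}$ with $u^\sigma>0$, one in each collar~$\sigma$, such that
\begin{equation}\tag{P1}
\begin{gathered}
 |\xi^\sigma|+|(\log u^\sigma)'|\le C_0T_m,\qquad (\log u^\sigma-\varphi_m)'\ge c_0T_m,\\
 \log u^\sigma=\varphi_m\quad\mbox{at}\quad t=d_{m-1}.
\end{gathered}
\end{equation}
A family of passages is \emph{admissible} if it satisfies two conditions.
\begin{enumerate}
\item[(P2)] At most $C_0m^3$ passages have order~$m$. In each collar, different passages have different modes.
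\item[(P3)] In every exit~$\sigma$ of~$\psi_m$, all passages of order at most~$m$ satisfy $Q_{\xi^\sigma}^{1/2}\le|\varphi_m'|-c_0T_m$.
\end{enumerate}

\begin{Theorem}\label{Thm.conversion}
Let $\tau$ be sufficiently large. For every admissible family there is $V\in C^\infty(\overline J)$, supported in the parts $0\le t\le\delta/2$ of the collars, with the following property. For each passage of the family, of order~$m$ say, there is a regular solution of $(-\Delta+V)w=0$ in~$J$ which equals $h^\sigma$ for $t\ge\delta/2$ in every collar~$\sigma$. Moreover,
\begin{equation}\label{size}
 \|w\|_{L^2(J)}\le CT_m\max_\sigma\max_{t\ge\delta/2}u^\sigma .
\end{equation}
\end{Theorem}

The proof is an iteration of Lemmata~\ref{Lem.radiation} and~\ref{Lem.screen} below. It is completed in Section~\ref{Sec.iteration}.

\subsection{A Carleman estimate}

The next lemma is the classical estimate of \cite[Ch.~XXVIII]{Ho}. We include the proof because of the boundary term.

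\begin{Lemma}\label{Lem.Carleman}
Let $\psi$ be a weight and $\varphi:=T\psi$ with $T$ sufficiently large. If $|V|\le1$ and $v$ is regular and vanishes near the ends, then
$$
 \|e^\varphi v\|_{H^1(J)}\le\|e^\varphi(-\Delta+V)v\|_{L^2(J)} .
$$
\end{Lemma}
\begin{proof}
Put $u:=e^\varphi v$. Then $e^\varphi\Delta v=\mathcal Su+\mathcal Au$, where $\mathcal S:=\Delta+|\nabla\varphi|^2$ and $\mathcal A:=-2\nabla\varphi\cdot\nabla-\Delta\varphi$. Since $\nabla u=\nu\,\partial_\nu u$ on the walls, integration by parts gives
\begin{align*}
 (\mathcal Su,\mathcal Au)&=\int_J\big\{2D^2\varphi(\nabla u,\nabla u)+2D^2\varphi(\nabla\varphi,\nabla\varphi)u^2+u\nabla u\cdot\nabla\Delta\varphi\big\}\\
 &\qquad-\int_{\partial J}\partial_\nu\varphi\,|\partial_\nu u|^2,\\
 (\mathcal Su,\mu u)&=\int_J\big\{\mu|\nabla\varphi|^2u^2-\mu|\nabla u|^2-u\nabla\mu\cdot\nabla u\big\}.
\end{align*}
By (W1) and (W2), for large~$T$,
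$$
 (\mathcal Su,\mathcal Au)-2T(\mathcal Su,\mu u)\ge cT\|\nabla u\|^2+cT^3\|u\|^2-CT\|\nabla\psi\cdot\nabla u\|^2 .
$$
Furthermore, $T\|\nabla\psi\cdot\nabla u\|^2\le T^{-1}\|\mathcal Au\|^2+CT\|u\|^2$ and $4T|(\mathcal Su,\mu u)|\le\|\mathcal Su\|^2+CT^2\|u\|^2$. Hence $\|\mathcal Su+\mathcal Au\|^2\ge cT\|\nabla u\|^2+cT^3\|u\|^2$, and the potential can be absorbed.
\end{proof}

\subsection{A radiation condition}

Let $J_0$ and $J_1$ be obtained from~$J$ by removing the parts $t\ge\delta/2$ and $t\ge t_1:=3\delta/4$ of the collars, respectively. Fix a smooth function $\chi_0(t)$ which vanishes near $-\delta$ and equals one for $t\ge0$.

\begin{Lemma}\label{Lem.radiation}
Let $\psi$ be a weight and $\varphi:=T\psi$ with $T$ sufficiently large. For each exit~$\sigma$, let $\Xi^\sigma$ be a set of modes with $Q_\eta^{1/2}\le|\varphi'|-c_0T$ in that collar. Let $|V|\le1$ and $f\in L^2(J)$, both vanishing outside~$J_0$. Then $(-\Delta+V)R=f$ has a regular solution in~$J_1$ such that
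$$
 \|e^{-\varphi}R\|_{L^2(J_0)}\le C\|e^{-\varphi}f\| .
$$
In every exit~$\sigma$, it satisfies $R_\eta(t_1)=0$ for all~$\eta$ and $R_\eta'(t_1)=0$ for $\eta\in\Xi^\sigma$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{Lem.Carleman} and the Riesz theorem, there is a linear map $f\mapsto g$ such that $\|e^{-\varphi}g\|\le\|e^{-\varphi}f\|$ and $\int g(-\Delta+V)v=\int fv$ for all regular~$v$ vanishing near the ends. Let $\chi$ be any smooth function vanishing near the ends. Testing with $\chi v$, where $v$ is in the domain of $-\Delta_D^\Omega$, we see that $|\int\chi g\,(1-\Delta)v|$ is bounded by a multiple of $\|v\|_{H^1}$. Thus $\chi g\in H_0^1(\Omega)$, and $g$ is a regular solution.

Normalize $\|e^{-\varphi}f\|=1$ and consider an exit~$\sigma$. By~\eqref{interior} with $\rho=1/T$,
$$
 \|g(t_1)\|+\|g'(t_1)\|\le CT^{3/2}e^{\varphi(t_1)} .
$$
Define a harmonic function $l^\sigma$ on $-\delta<t<t_1$ as follows. For $\eta\in\Xi^\sigma$, its component has the same Cauchy data at~$t_1$ as~$g_\eta$. For the other modes, it vanishes at $-\delta$ and equals $g_\eta(t_1)$ at~$t_1$.

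For a solution of~\eqref{ODE}, the logarithmic derivative of $(Q_\eta v_\eta^2+v_\eta'^2)^{1/2}$ is bounded in modulus by $Q_\eta^{1/2}+1$. We apply this to the components of the first kind, and convexity to those of the second kind. Since $\varphi(t)=\varphi(t_1)+\int_t^{t_1}|\varphi'|$, the result is
$$
 \|l^\sigma(t)\|+\|(l^\sigma)'(t)\|\le e^{\varphi(t)-cT}\qquad\mbox{for}\quad t\le\delta/2 .
$$
The function $g-\sum_\sigma\chi_0l^\sigma$ satisfies the required conditions at~$t_1$. It solves the equation with right hand side $f-\mathcal Ef$, where $\mathcal Ef:=\sum_\sigma(-\Delta+V)(\chi_0l^\sigma)$. The operator~$\mathcal E$ has norm at most $1/2$ in $L^2(J_0,e^{-2\varphi})$. It remains to apply the construction to $(1-\mathcal E)^{-1}f$.
\end{proof}

\subsection{A moment problem}

We use a theorem of Siegel~\cite{Si}, see also Kolchin~\cite{Ko}. \emph{Suppose that $\alpha_i-\frac12\notin\Int$, that $\alpha_i\pm\alpha_{i'}\notin\Int$ for $i\ne i'$, and that the complex numbers $\beta_j^2$ are non-zero and distinct. Then the Bessel functions $J_{\alpha_i}(\beta_js)$, $Y_{\alpha_i}(\beta_js)$, $J_{\alpha_i}'(\beta_js)$ are algebraically independent over $\mathbb C(s)$.}

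Equation~\eqref{ODE} is Bessel's equation of order $\omega p$ in the variable $iqs$, and $\omega$ is irrational. Hence, if a basis of solutions is chosen for each mode, the products of two basis solutions, indexed by unordered pairs, are linearly independent. We need a quantitative form of this fact.

Fix a collar and a large number~$K$. Let $E$ be the space of harmonic functions containing only modes $|\eta|\le K$. Given a point~$t_*$, we equip~$E$ with the Euclidean norm of the Cauchy data at~$t_*$. A basis of~$E$ is \emph{adapted} if it is orthonormal and each of its elements contains a single mode.

\begin{Lemma}\label{Lem.moment}
Let $\Xi$ be a set of $N\le(\log K)^5$ modes with $|\xi|\le K$. Let $I\subset[0,\delta/2]$ be an interval with $|I|\ge(\log K)^{-3}$. Then the middle third of~$I$ contains a point~$t_*$ with the following property. Take any adapted basis, and let $\mathcal P$ be the set of unordered pairs $\{v,\tilde v\}$ of its elements, possibly equal, at least one of which has its mode in~$\Xi$. There are smooth functions $W_A$, $A\in\mathcal P$, supported in $|t-t_*|\le1/K$, such that
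$$
 \int W_A\,v\tilde v\;r^2\,dt\,dY\,dZ=\delta_{A,\{v,\tilde v\}}\qquad\mbox{for all}\quad\{v,\tilde v\}\in\mathcal P .
$$
For every $l\ge0$ they satisfy $\|W_A\|_{C^l}\le C_l\Lambda^{l+1}$, where $\Lambda:=\exp\big((\log K)^{17}\big)$.
\end{Lemma}
\begin{proof}
Adapted bases differ by orthogonal $2\times2$ matrices. It is thus enough to treat the basis with Cauchy data $(1,0)$ and $(0,1)$.

For $\theta\in\Int^2$ with $1\le\theta_1,\theta_2\le2K$, put $c_\theta:=\cos\theta_1Y\cos\theta_2Z$. The integral $\int c_\theta e_\xi e_\eta\,dY\,dZ$ equals $1/4$ if $\theta=\xi+\eta$. It vanishes unless $\eta_i\in\{\xi_i+\theta_i,|\xi_i-\theta_i|\}$ for $i=1,2$. So it is non-zero for only $n\le16N$ pairs from~$\mathcal P$. Let $f_1,\dots,f_n$ be the products of the radial parts of these pairs, and consider the matrix
$$
 \mathcal M_\theta:=\big(f_i^{(l)}(t_*)\big)_{1\le i\le n,\ 0\le l<n}.
$$
Recall that $\partial_t=\pm s\partial_s$. By~\eqref{omega} and repeated use of~\eqref{ODE}, its entries are polynomials in $s(t_*)$ of degree less than~$n$ with integer coefficients. The polynomial $\det\mathcal M_\theta$ is not zero. Indeed, it differs by a non-vanishing factor from the Wronskian of $n$ fixed linearly independent analytic functions.

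As $\theta$ varies, these polynomials have at most $CK^2N^2$ complex roots in total. Choose $t_*$ so that $s(t_*)$ is at distance at least $K^{-3}$ from all of them. The leading coefficients are integers, so $|\det\mathcal M_\theta|\ge K^{-3n^2}$.

The functions $f_i$ are holomorphic and bounded by~$C$ in the disc $|t-t_*|\le1/K$. Therefore $|f_i^{(l)}|\le K^{2n}$ for $l\le n$ in the disc of half this radius. By Cramer's rule, $\|\mathcal M_\theta^{-1}\|\le K^{Cn^2}$.

Let $\chi$ be a Gevrey function supported in $[-1,1]$ with $\int\chi=1$ and $|\chi^{(l)}|\le C^{l+1}l!^2$. Put $\chi_\rho(t):=\rho^{-1}\chi((t-t_*)/\rho)$. The numbers $(-1)^l\int\chi_\rho^{(l)}f_i\,dt$ differ from the entries of $\mathcal M_\theta$ by $O(\rho K^{2n})$. Take $\rho:=K^{-C'n^2}$ with $C'$ large. Then the matrix of these numbers also has an inverse of norm at most $K^{Cn^2}$. This yields linear combinations $g_i$ of $\chi_\rho,\dots,\chi_\rho^{(n-1)}$ with $\int g_if_j\,dt=\delta_{ij}$ and $\|g_i\|_{C^l}\le C_lK^{Cn^3(l+1)}$.

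For a pair~$A$ with modes $\xi,\eta$, take $\theta=\xi+\eta$ and put $W_A:=4r^{-2}g_ic_\theta$, where $i$ is the index of~$A$.
\end{proof}

\subsection{Screens}

\begin{Lemma}\label{Lem.screen}
Fix $C_1$ and let $T$ be sufficiently large. Let $N\le(\log T)^5$, and let $I\subset[0,\delta/2]$ be an interval with $|I|\ge(\log T)^{-3}$. On the part $t\in I$ of a collar, let $h_j=u_je_{\xi_j}$ and $v_j$, $1\le j\le N$, be harmonic. Assume that the modes $\xi_j$ are distinct and that
$$
 |\xi_j|+|\log u_j|\le C_1T,\qquad [v_i,v_j]=0,\qquad\|v_j(t)-h_j(t)\|\le e^{-\sqrt T}u_j(t).
$$
Then there are a smooth $W$, supported over the interior of~$I$, and regular functions $z_j$, equal to~$v_j$ near $\inf I$ and to~$h_j$ near $\sup I$, such that
$$
 \|W\|_{C^l}\le C_l/T\quad(l\ge0),\qquad\|(-\Delta+W)z_j\|_{L^2}\le e^{-2T^2}.
$$
\end{Lemma}
\begin{proof}
Put $K:=T^3$ and take $t_*$ from Lemma~\ref{Lem.moment} with $\Xi=\{\xi_j\}$. Call a quantity \emph{negligible} if it is $O(e^{-cT^{5/2}})$. Divide $h_j$ and~$v_j$ by $\|h_j\|_E$, which lies between $e^{-CT}$ and $e^{CT}$. Choose an adapted basis containing, for the mode~$\xi_j$, the function $h_j$ and a function $\tilde h_j$ with $[h_j,\tilde h_j]=1$.

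Let $g_j\in E$ be the part of~$v_j$ with $|\eta|\le K$. Basis elements are bounded by~$C$ in the slab $|t-t_*|\le1/K$, so~\eqref{convex} gives
\begin{equation}\label{close}
 \|g_j-h_j\|_E\le CKe^{-\sqrt T}.
\end{equation}
Again by~\eqref{convex}, $v_j-g_j$ and its $t$-derivative are negligible at distance at least $|I|/10$ from~$\partial I$. In particular, $[g_i,g_j]$ is negligible.

\emph{The transfer map.}
Let $W$ be small and supported in the slab, and let $h\in E$. We solve $(-\Delta+W)z=0$ under two conditions. The components with $|\eta|\le K$ agree with those of~$h$ to the right of the slab. The remaining components vanish on~$\partial I$. For $W=0$, the Green operator of this problem has norm at most~$C$ in $L^2$ of the slab. Hence a Neumann series produces~$z$, with $z-h=O(\|W\|_\infty\|h\|_E)$ in this space.

To the left of the slab, the components of~$z$ with $|\eta|\le K$ define an element $\mathcal T_Wh\in E$. The other components contribute nothing to the Wronskian of two such solutions on either side of the slab. Green's formula therefore gives, for $h,v\in E$,
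\begin{equation}\label{transfer}
 [\mathcal T_Wh,\mathcal T_Wv]=[h,v],\qquad[\mathcal T_Wh-h,v]=\int Wzv\;r^2\,dt\,dY\,dZ .
\end{equation}

\emph{Choice of the potential.}
We require that
\begin{equation}\label{system}
 [\mathcal T_Wh_j-g_j,v]=0
\end{equation}
for every~$j$ and every basis element $v\notin\{h_1,\dots,h_{j-1}\}$. The corresponding pairs $A=\{h_j,v\}$ are distinct elements of~$\mathcal P$. Put $W:=\sum x_AW_A$, summing over these pairs. By~\eqref{transfer}, the system~\eqref{system} takes the form
$$
 x_A=[g_j-h_j,v]+O\big(\Lambda^4|x|_\infty^2\big),
$$
with a remainder that is continuous in~$x$. By~\eqref{close} and Brouwer's theorem, it has a solution with $|x|_\infty\le K^2e^{-\sqrt T}$. Since $\log\Lambda=(3\log T)^{17}$, the bounds on~$W$ follow. We also get $\|\mathcal T_Wh_j-h_j\|_E\le1/T$.

\emph{The omitted equations.}
By~\eqref{system}, $y_j:=\mathcal T_Wh_j-g_j$ has the form $\sum_{i<j}y_{ij}\tilde h_i$. For $i<j$ we have $[h_i,h_j]=0$, so the first identity in~\eqref{transfer} gives
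$$
 -[g_i,g_j]=[\mathcal T_Wh_i,y_j]+[y_i,g_j]=y_{ij}+[\mathcal T_Wh_i-h_i,y_j]+[y_i,g_j-h_j].
$$
The last two terms together are at most $\frac12\max_{i',j'}|y_{i'j'}|$ in modulus. Hence all $y_{ij}$ are negligible. Since $\tilde h_i$ and $\tilde h_i'$ are $O(e^{CT})$, the functions $y_j$ and $y_j'$ are negligible throughout~$I$.

\emph{Gluing.}
Let $z$ be the solution associated with $h=h_j$. By~\eqref{convex}, its part with $|\eta|>K$ is negligible at distance at least $|I|/10$ from the slab and from~$\partial I$. Thus $z-v_j$ is negligible on the second tenth of~$I$, and $z-h_j$ is negligible on the ninth tenth, both with their $t$-derivatives. Interpolating on these two intervals by cut-off functions of~$t$ gives~$z_j$.
\end{proof}

\subsection{The iteration}\label{Sec.iteration}

\begin{proof}[Proof of Theorem~\ref{Thm.conversion}]
Label the passages by~$j$. By induction on~$m$, starting from $V_0=0$, we construct smooth potentials $V_m$ with $|V_m|\le1$, supported in the parts $0\le t\le d_m$ of the collars. For all passages of order at most~$m$ we also construct regular functions $w_{j,m}$ such that
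\begin{equation}\label{induction}
 w_{j,m}=h_j^\sigma\quad\mbox{for}\quad t\ge d_m,\qquad\|(-\Delta+V_m)w_{j,m}\|\le e^{-T_m^2}.
\end{equation}
Note that $m\le C\log T_m$.

Suppose that step $m-1$ is complete. For the passages of order less than~$m$, put $\tilde w_j:=w_{j,m-1}$. For those of order~$m$, put $\tilde w_j:=\sum_\sigma\chi_0h_j^\sigma$. The errors $f_j:=(-\Delta+V_{m-1})\tilde w_j$ vanish for $t>d_{m-1}$. For the old passages,
$$
 \|e^{-\varphi_m}f_j\|\le e^{CT_m-T_{m-1}^2},\qquad u_j^\sigma\ge e^{-CT_m}.
$$
Let $I_m$ be the middle third of $[d_{m-1},d_m]$. For the new passages, (P1) gives $u_j^\sigma\le e^{\varphi_m}$ for $t\le d_{m-1}$, and
$$
 \|e^{-\varphi_m}f_j\|\le CT_m,\qquad u_j^\sigma\ge e^{\varphi_m+cT_m/m^2}\quad\mbox{on}\quad I_m .
$$

By~(P3) we can apply Lemma~\ref{Lem.radiation} with $\varphi=\varphi_m$ and with $\Xi^\sigma$ the set of modes of all passages of order at most~$m$. Let $R_j$ be the solution corresponding to~$f_j$. Then $v_j:=\tilde w_j-R_j$ solves $(-\Delta+V_{m-1})v_j=0$ in~$J_1$. The bounds above and~\eqref{interior} with $\rho=1/T_m$ give, for old and new passages alike,
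$$
 \|v_j(t)-h_j^\sigma(t)\|\le e^{-\sqrt{T_m}}\,u_j^\sigma(t)\qquad\mbox{on}\quad I_m .
$$

We claim that $[v_i,v_j]=0$ in every collar. In an exit we compute it mode by mode for $\delta/2<t<t_1$. A mode from~$\Xi^\sigma$ is present in only one of the functions~$v_j$, by~(P2). The components of all~$v_j$ in any other mode vanish at~$t_1$. This proves the claim in the exits. By Green's formula in~$J_1$, the Wronskians of all the collars add up to zero. There is only one entrance, so the claim holds there too.

Lemma~\ref{Lem.screen} now applies in every collar with $T=T_m$ and $I=I_m$. Let $V_m$ be $V_{m-1}$ plus the resulting potentials~$W$. Let $w_{j,m}$ equal $z_j$ over~$I_m$, equal $h_j^\sigma$ for larger~$t$, and equal $v_j$ in the rest of~$J$. Then~\eqref{induction} holds. Since $\sum_m1/T_m\le C/\tau$, we keep $|V_m|\le1$, and $V_m$ converges in $C^\infty(\overline J)$ to a potential~$V$.

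Finally, let $\chi$ be a cut-off which equals one on~$J_0$, depends only on~$t$ in the collars, and vanishes near the ends. Apply Lemma~\ref{Lem.Carleman}, with a fixed value of~$T$, to $\chi w_{j,m}$. The commutator with~$\chi$ involves only the functions $h_j^\sigma$ for $t\ge\delta/2$. Hence $w_{j,m}$ is bounded in $H^1(J)$ as $m\to\infty$. Any weak limit is the required solution and satisfies~\eqref{size}.
\end{proof}

\section{Construction of the eigenfunction}\label{Sec.eigen}

\subsection{Existence of weights}

\begin{Lemma}\label{Lem.weights}
If $\eps$ is small, every collar of every junction is the entrance of a weight. For a contraction, the weight can be chosen so that $|\psi'|=\sqrt r\,e^{O(\delta)}$ in both collars, with an absolute constant in $O(\delta)$.
\end{Lemma}
\begin{proof}
Over a joint and the adjacent parts of the wedges, consider
$$
 X:=x+\frac{a'}{2a}\,y^2+\frac{b'}{2b}\,z^2 .
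$$
In a wedge it agrees with $r+\mathrm{const}$ up to terms of fourth order in $(y,z)$. We add these terms to~$X$, cut off in~$x$, so that $X=r+\mathrm{const}$ near the collars. The function~$X$ does not depend on~$\eps$. On the walls $\partial_\nu X=O(\eps^3)$, and $\partial_\nu X=0$ near the collars and on the straight part of a node.

Let $0\le\zeta(X)\le1$ be a cut-off which vanishes on the collars and on the middle half of the straight part, and equals one near the set where $\partial_\nu X\ne0$. Given a smooth~$F$ and $\gamma>0$, put
\begin{equation}\label{ansatz}
 f:=F(X)-\gamma\,\zeta(X)\,(y^2+z^2).
\end{equation}
The second term contributes at most $-c\eps\zeta$ to $\partial_\nu f$. Hence $\partial_\nu f\le0$ for small~$\eps$.

\emph{Contractions.}
Choose a smooth function $\varrho>\frac12|(\log(a/b))'|$ whose integral over the contraction is $O(\delta)$. Let $F':=\pm(ab)^{-1/2}\exp(\pm\int^x\varrho)$. Then
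$$
 F''+F'a'/a>0,\qquad F''+F'b'/b>0 .
$$
Let $3\gamma$ be smaller than the minima of both expressions. On the axis $y=z=0$ we have $\nabla f=(F',0,0)$ and
$$
 D^2f=\mathrm{diag}\big(F'',\ F'a'/a-2\gamma\zeta,\ F'b'/b-2\gamma\zeta\big).
$$
So (W2) holds on the axis with $\mu=F''-\gamma$, and hence in~$\overline J$ for small~$\eps$. In the collars, $|\partial_tf|=r|F'|=\sqrt r\,e^{O(\delta)}$. We take $\psi=f$. The two signs give the two entrances.

\emph{Nodes.}
It suffices to find~$f$ with (W1) and (W3). Indeed, $\psi=e^{\beta f}$ then satisfies (W2) for large~$\beta$, with $\mu=\beta\psi(1+\sup\|D^2f\|)$. For a node with two collars, take $F(X)=\pm X$ in~\eqref{ansatz}.

For a node with four collars, map~$G$ conformally onto the upper half-plane so that the end of the entrance arm goes to infinity. The imaginary part~$g$ of this map has no critical points, and $\partial_\nu g<0$. Let $x$ be the outward coordinate along an arm. Since $g>0$, its Fourier series in the arm is dominated by the first term. Hence $\pm\partial_xg\ge0$ for $x\ge x_0$, with the plus sign in the entrance arm and the minus sign in the others.

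In each arm replace $g$ by $\chi(x)g\pm F_0(x)$. Here $\chi$ passes from $1$ to~$0$ on $[x_0+1,x_0+2]$. The function $F_0$ vanishes for $x\le x_0$ and has a positive derivative afterwards, equal to a large constant for $x\ge x_0+1$. The new function has no critical points and a non-positive normal derivative, and it is affine in~$x$ far out. We rescale it to $\eps G\times(-\eps,\eps)$. Along each arm we continue it by a positive multiple of~\eqref{ansatz}, with $F(X)=\pm X+\mathrm{const}$.
\end{proof}

\subsection{Choice of modes}

Put $\tau_m:=\tau\lambda^{2m}$. The symbol $o(1)$ refers to $\tau\to\infty$ and is uniform in~$m$. For $m\ge3$, the modes of \emph{height}~$m$ are
\begin{align*}
 &(1,q)\quad\mbox{with}\quad|\pi q/(2\eps)-\lambda^{-2}\tau_m|\le\sqrt{\tau_m}&&\mbox{if $m$ is even},\\
 &(p,1)\quad\mbox{with}\quad|\omega p-\lambda^{-2}\tau_m|\le\sqrt{\tau_m}&&\mbox{if $m$ is odd}.
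\end{align*}
We say that modes of even height \emph{travel} to the right, from $r=1/M$ to $r=M$, and that modes of odd height travel to the left. Define the \emph{rate} of a mode as $(Q_\eta/r)^{1/2}$. Up to a factor $1+o(1)$, the rate of a mode of height~$m$ is
\begin{equation}\label{rates}
 \lambda^{-5}\tau_m\ \mbox{ at departure},\qquad\lambda^{-2}\tau_m\ \mbox{ at } r=1,\qquad\lambda\tau_m\ \mbox{ at arrival}.
\end{equation}
Thus the rate increases in both directions of travel. This is where two transverse dimensions are needed.

We also fix a \emph{central mode}~$\xi_0$ whose rate is $\lambda\tau_1$ at $r=1/M$ and $\lambda\tau_2$ at $r=M$, up to $1+o(1)$. These are two linear equations for $p^2$ and~$q^2$. They have a positive solution because $\tau_2/\tau_1<M$. Adding them gives
\begin{equation}\label{gap}
 Q_{\xi_0}\big|_{r=1}=\Big(\frac{\lambda^2+\lambda^{-2}}{\lambda^6+\lambda^{-6}}+o(1)\Big)\tau_2^2 .
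\end{equation}
In contrast, $Q_\eta|_{r=1}\ge(1-o(1))\tau_2^2$ for all modes of height at least three.

In every wedge we place the potential well $-\beta\chi(r)/r^2$. Here $0\le\chi\le1$ is smooth, equals one near $r=1$ and has small support. The radial equation becomes
\begin{equation}\label{radial}
 u''=(Q_\eta-\beta\chi)u,\qquad|\log r|\le\log M+\delta .
\end{equation}
Consider the boundary conditions $u'=-Q_\eta^{1/2}u$ at the right end and $u'=Q_\eta^{1/2}u$ at the left end. Choose $\beta>0$ so that the lowest eigenvalue of this problem is zero for $\eta=\xi_0$. Let $u_{\xi_0}>0$ be the eigenfunction, with maximum one.

A fixed test function shows that $\beta\le\max_{\mathrm{supp}\,\chi}Q_{\xi_0}+C$. If the support of~$\chi$ is small enough, \eqref{gap} then gives $c\tau_m^2\le Q_\eta-\beta\chi\le C\tau_m^2$ for all modes of height~$m$. For such a mode, let $u_\eta^\rightarrow$ be a positive solution of~\eqref{radial} satisfying the condition at the right end. Define $u_\eta^\leftarrow$ in the same way using the left end.

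The logarithmic derivative $\varkappa$ of a solution satisfies $\varkappa'=Q_\eta-\beta\chi-\varkappa^2$. Comparison in this Riccati equation shows that both functions decrease in the direction of the arrow, with $c\tau_m\le|\varkappa|\le C\tau_m$, and that
\begin{equation}\label{Riccati}
 |\varkappa|=(1+o(1))\,Q_\eta^{1/2}\qquad\mbox{in both collars}.
\end{equation}
The function $u_{\xi_0}$ also satisfies~\eqref{Riccati}, and it decreases towards both ends. Unless stated otherwise, a mode of height~$m$ is taken with the radial solution which decreases in its direction of travel.

In the contractions we use $\Gamma=\lambda^2$, so that $T_m=\tau_m$. The entrance of~$\psi_m$ is on the left for even~$m$ and on the right for odd~$m$. The central mode is regarded as arriving with height~$2$ on its right and with height~$1$ on its left.

\begin{Lemma}\label{Lem.rule}
Let a mode of height~$m$ arrive at a contraction. Suppose that the wedge on the other side carries either
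\begin{enumerate}
\item[\rm(i)] a mode of height at most $m+2$ travelling in the same direction, or
\item[\rm(ii)] a mode of height less than~$m$, with any positive combination of $u_\eta^\rightarrow$ and $u_\eta^\leftarrow$ as its radial part.
\end{enumerate}
Then suitable positive multiples of the two solutions form a passage of order~$m$. Any family of such passages satisfies~{\rm(P3)}.
\end{Lemma}
\begin{proof}
By~\eqref{rates}, the rate is $\lambda\tau_m$ in the entrance and at most $\lambda^{-1}\tau_m$ in the exit. Passages of lower order have rates at most $\lambda\tau_{m-1}=\lambda^{-1}\tau_m$ in both collars. By Lemma~\ref{Lem.weights}, $|\varphi_m'|/\sqrt r=\tau_m$. All these statements hold up to factors $e^{O(\delta)}(1+o(1))$. In view of~\eqref{Riccati}, they imply (P1) and (P3) once $\delta$ is small compared with $\log\lambda$.
\end{proof}

The last condition in~(P1) fixes the ratios of the amplitudes in the wedges adjacent to a junction. We measure amplitudes at the points $t=d_{m-1}$, and call a decrease of their logarithm a \emph{drop}. The drop across a junction crossed with order~$m$ is comparable to~$T_m$, by~(W3). The drop across a wedge with a travelling mode of height~$m$ is comparable to~$\tau_m$.

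\subsection{The waveguide}

\begin{proof}[Proof of Theorem~\ref{Thm.main} for $k=1$ and of Theorem~\ref{Thm.tube}]
Put the central mode in one wedge. Put modes of heights $4,6,8,\dots$ in the successive wedges to its right, and modes of heights $3,5,7,\dots$ in those to its left. Starting from the central wedge, choose the amplitudes so that the data at each contraction are a multiple of a passage. This is possible by Lemma~\ref{Lem.rule}.

Modulo the periods there are finitely many junctions. For each class, translate all its passages to one representative. They form an admissible family, so Theorem~\ref{Thm.conversion} provides a single potential serving all of them. These potentials and the wells define a smooth periodic~$V$. The solutions in the junctions and in the wedges fit together to a non-zero regular solution~$w$ of $(-\Delta+V)w=0$ in~$\Omega$.

In the $n$-th wedge on either side the amplitude is at most $\exp(-c\tau\lambda^{4n})$. Together with~\eqref{size}, this gives~\eqref{decay}. By Caccioppoli's inequality, $w\in H_0^1(\Omega)$, so $w$ is an eigenfunction. The eigenspace is invariant under translation by a period, which has no eigenvectors in $L^2(\Omega;\mathbb C)$. Hence it has infinite dimension.

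Finally, $\lambda>1$ was arbitrary, and~\eqref{omega} allows arbitrarily small~$\eps$.
\end{proof}

\subsection{The networks}

Two new points arise for $k\ge2$. A node may lower the height by a bounded amount, and long links must make up for this loss. Moreover, the amplitudes must be consistent around the cycles of the network.

\begin{proof}[Proof of Theorem~\ref{Thm.main} for $k=2,3$]
\emph{Passages through nodes.}
For a mode of height~$n$, $Q_\eta^{1/2}$ is comparable to~$\tau_n$. Hence there is an integer $D\ge1$, independent of~$L$, with the following property for $\varphi=\tau_n\psi$, where $\psi$ is any of the chosen weights of a node. The inequalities in (P1) and (P3) hold in the exits for modes of height at most $n-D$. Those in (P1) hold in the entrance for arriving modes of height $n+D$ or $n+D+1$.

Put $B:=2D+1$ and use $\Gamma=\lambda^{2B}$ in the nodes, so that $T_m=\tau_{Bm}$. Let the entrance of~$\psi_m$ run cyclically through the collars. A passage of order~$m$ involves heights at most $Bm+D+1=B(m+1)-D$. So (P3) holds for any family of such passages.

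\emph{A spanning tree.}
Put the central mode in a middle wedge of one link. The two end nodes of this link have \emph{level} one, and it is their \emph{parent link}. The level~$\ell$ of any other node is one plus its graph distance from these two nodes. As its parent link we choose a link to a node of level $\ell-1$.

Set $n_\ell:=4B\ell-D$. A node of level~$\ell$ is given an order $m\in[4\ell,4\ell+3]$ for which the entrance faces the parent link. The wedges at its exits receive the height $n_\ell$ or $n_\ell-1$, whichever travels away from the node. The height required at its entrance is at most $n_\ell+4B$. Along the parent link we raise the height in steps of two until this value is reached, and then keep it constant. This is possible if $L\ge20B$.

The amplitudes on the tree are now determined. Summing the drops, we find that their logarithms at a node of level~$\ell$ lie between $-CL\tau_{n_\ell}$ and $-c\tau_{n_\ell}$. Here and in the next step, $c$ and $C$ are independent of~$L$ and of the number~$S$ introduced below.

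\emph{The remaining links.}
Such a link joins a node of level~$\ell$ to a node of level $\ell$ or $\ell+1$. Let $S>4B$ be even, and let $n$ be the even one of the numbers $n_\ell+S$, $n_\ell+S+1$. We give one of the two middle wedges the height $n+S-1$. On its left we use a non-decreasing sequence of even heights, with steps $0$ or~$2$, going from the value prescribed at the node up to $n+S$. On its right we do the same with odd heights, going from the other node up to $n+S+1$.

Case~(ii) of Lemma~\ref{Lem.rule} applies at both ends of the middle wedge. The two halves of the link prescribe the amplitudes at these ends. Let $\Theta$ be the logarithm of the ratio of the left amplitude to the right one. A positive combination of $u_\eta^\rightarrow$ and $u_\eta^\leftarrow$ has the prescribed amplitudes provided that
\begin{equation}\label{match}
 |\Theta|\le c\,\tau_{n+S}.
\end{equation}

To arrange this, consider two sequences of heights on each half. The \emph{late} sequence stays constant as long as possible. Its total drop is at most $CL\tau_{n_\ell}+C\tau_{n+S}$. The \emph{early} sequence climbs at once to $n$ or $n+1$ and stays there as long as possible. Its total drop is at least $cL\tau_n$ if $L\ge10S$.

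Take first~$S$ and then~$L$ large. Then $\Theta<0$ if the left half is early and the right half is late, and $\Theta>0$ in the opposite case. We can pass from the first arrangement to the second by changing one height at a time by two, among heights not exceeding $n+1$. Each change alters~$\Theta$ by at most $C\tau_n$. So some arrangement has $|\Theta|\le C\tau_n=C\lambda^{-2S}\tau_{n+S}$. For large~$S$ this implies~\eqref{match}.

\emph{Conclusion.}
The heights used near a node of level~$\ell$ differ from~$n_\ell$ by a bounded amount. Therefore only $O(m^3)$ wedges can receive the height~$m$, while there are at least $c\sqrt{\tau_m}$ modes of that height. For large~$\tau$ we reserve in advance a separate mode for each wedge and each of its possible heights. Then (P2) holds.

We apply Theorem~\ref{Thm.conversion} to each of the finitely many classes of junctions and obtain $V$ and~$w$ as for $k=1$. Outside the tree, the amplitude decreases from the nodes towards the middle wedge, where the radial part is convex. So~\eqref{decay} follows from the bound at the nodes and from~\eqref{size}. The rest of the proof is unchanged.
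\end{proof}

\section{Possible extensions}\label{Sec.end}

\subsection{Combined boundary conditions}

There is a version with Dirichlet and Neumann conditions on opposite sides, as in~\cite{K}. Let $\Omega_+$ be the part $y>0$, $z>0$ of the tube of Theorem~\ref{Thm.tube}. Let $-\Delta_{DN}^{\Omega_+}$ be the Laplacian with Neumann conditions on the two flat faces and Dirichlet conditions on the two curved ones.

\begin{Theorem}
There is a real periodic $V\in C^\infty(\overline{\Omega_+})$ such that zero is an eigenvalue of $-\Delta_{DN}^{\Omega_+}+V$ of infinite multiplicity.
\end{Theorem}
\begin{proof}
We repeat the construction for $k=1$ among functions even in~$y$ and in~$z$. This amounts to using only modes with $p$ and~$q$ odd. The weights are even, so Lemma~\ref{Lem.radiation} holds in this class. The frequencies $\theta=\xi+\eta$ in Lemma~\ref{Lem.moment} have even components, so the screens are even. Hence $V$ and~$w$ are even, and we restrict them to~$\Omega_+$.
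\end{proof}

\subsection{Higher dimensions}

Theorems~\ref{Thm.main} and~\ref{Thm.tube} give examples in every $\Real^d$ with $d\ge3$. It suffices to take the product of~$\Omega$ with a cube and to subtract the lowest Dirichlet eigenvalue of the cube from~$V$.

\subsection{Removing the potential}

We do not know whether $-\Delta_D^\Omega$ itself can have an eigenvalue in a periodic domain. In particular, the problem of~\cite{BDE} on periodically curved tubes remains open. Our screens act on entire cross-sections at arbitrarily fine scales, and we see no way to replace them by deformations of the walls. On the other hand, by consequence~(b) in the Introduction, a proof of absolute continuity for general periodic waveguides cannot rest on the decay of the Floquet resolvent.

\end{document}
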